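\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsthm,amsmath,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Condition}{Condition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Example}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Quasi-periodically driven systems beyond the Ehrenfest time}
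\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semiclassical limit of a Schr\"odinger equation whose potential is quasi-periodic in time and does not depend on the Planck constant $h$.
The evolution is unitary, and the classical motion may be regular, chaotic or mixed.
For almost every drive of any given finite smoothness, quantum and classical correlation functions are shown to agree up to times $h^{-\delta}$, with an error that is a positive power of $h$.
The exponent $\delta>0$ does not depend on the Lyapunov exponents.
On the same time scale, the Wigner function of any prescribed state follows the Liouville equation in the weak sense, with probability tending to one.
For infinitely smooth drives the results hold up to times $\exp(|\log h|^{\theta})$, for any $\theta<1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

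This paper concerns the long time semiclassical limit of a particle driven at two or more incommensurate frequencies.
Its wave function solves
\begin{equation}\label{eq:schr}
 ih\,\partial_t\psi=-\frac{h^2}{2}\Delta\psi+\frac12\,(x\cdot Ax)\,\psi
 +\Big(V_0(\omega t,x)+\sum_{l=1}^m g_l(\omega t)\,U_l(x)\Big)\psi,\qquad x\in\R^n .
\end{equation}
Here $A\ge0$ is a symmetric matrix, $\omega\in\R^\nu$ with $\nu\ge2$ is a Diophantine vector, $V_0$ is an arbitrary bounded potential that is smooth in $x$, and $U_1,\dots,U_m$ are fixed trigonometric functions.
The profile $g=(g_l)$ is a function on the torus $\T^\nu$, and may be arbitrarily small.
It is chosen once, and nothing in the potential depends on $h$.
We ask for how long the quantum evolution follows the classical one as $h\to0$.

By Egorov's theorem it does so up to the Ehrenfest time $c|\log h|$, where $c$ is inversely proportional to the largest classical expansion rate \cite{BGP,BR}.
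This time scale goes back to \cite{BZ}, and what happens after it has long been debated.
Zurek \cite{Zurek} argued that a chaotic system needs decoherence by an environment in order to remain classical.
Ballentine and his coauthors \cite{BYZ,WB} argued, with numerical support, that no environment is needed if quantum expectations are compared with classical ensembles.
Tomsovic and Heller \cite{TH} observed that semiclassical approximations remain accurate well after the Ehrenfest time.
Noise and additional driving frequencies are known in physics to weaken interference effects \cite{OAH,CGS}.
Proving correspondence for times polynomial in $1/h$, for a unitary evolution whose classical motion may be exponentially unstable, is a basic problem of semiclassical analysis.

The rigorous results nearest to ours are those of Hern\'andez, Ranard and Riedel \cite{HRR1,HRR2} and of Galkowski and Zworski \cite{GZ}.
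They reach polynomial times without assumptions on the type of classical motion, but they concern open systems.
The quantum evolution there is a Lindblad equation and the classical one is a Fokker--Planck equation, so diffusion removes the small scales on both sides.
A Lindblad equation also arises when one averages over a white noise drive, but such an average does not describe any single unitary evolution.
In \eqref{eq:schr} a pure state stays pure, and no small scale is ever removed.

Unitary evolutions over long times have been analyzed when the classical flow is Anosov; see \cite{Schubert}, and \cite{IV,Moy} for perturbations that depend on $h$.
These works rely on WKB approximations or Egorov's theorem together with hyperbolicity.
We know of no earlier result on a polynomial time scale that covers fixed Hamiltonians with mixed phase space.

We solve the problem for almost every quasi-periodic drive.
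The first result, Theorem \ref{thm:state}, treats individual states.
For any initial state chosen independently of $g$, the Wigner function stays weakly close to the solution of the Liouville equation with the same initial value, up to time $h^{-\delta}$ and with probability tending to one.
It follows from the quantitative bounds in Theorem \ref{thm:bound}.

The second result, Theorem \ref{thm:as}, is about one fixed Hamiltonian and all small $h$.
For almost every $g$, all smooth quantum correlation functions differ from the classical ones by $O(h^{1/10})$ up to time $h^{-\delta}$.
In particular this property is prevalent among drives of class $C^k$, for every finite $k$.

The proof writes the difference of the two evolutions as a sum over unit time steps.
Each term pairs the quantum error made at time $j$ with the classical observable transported back from the final time to time $j$.
The error is small only in a negative Sobolev norm, while the derivatives of the observable may be exponentially large.
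Two facts overcome this.
The orbit $\omega t$ passes only once, in polynomial time, through a thin tube around $\omega j$.
Hence a small part of the frozen profile $g$ can be resampled in that tube without changing the quantum past (Proposition \ref{prop:pulse}).
This resampling moves any two nearby classical points in a non-degenerate way.
As a result the transported observable, tested against a fixed function, behaves as if it had almost $n$ derivatives (Lemma \ref{lem:sobolev}).
No bound on the long time derivative of the flow is used.

Extracting independent parameters from the profile of a quasi-periodic potential is an idea from localization theory \cite{Chan,Chulaevsky}.
The use of the two-point motion to study a single realization of a random flow is familiar from \cite{DKK}.
The integration by parts in Lemma \ref{lem:twopoint} is the finite dimensional form of the one in Malliavin calculus \cite{Bismut}.

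The method needs at least two frequencies and non-analytic profiles.
It does not treat autonomous or time-periodic Hamiltonians.

\subsection{Organization}
Section \ref{sec:model} describes the two evolutions and the law of the drive, and gives examples.
The results for individual states are stated in Section \ref{sec:state}, and the almost sure result for ensembles in Section \ref{sec:ensemble}.
The statements of these three sections are proved in Sections \ref{sec:model-pf}, \ref{sec:state-pf} and \ref{sec:ensemble-pf}.

\subsection{Notation}
We write $\T^\nu=\R^\nu/\Z^\nu$ and $z=(x,p)\in\R^{2n}$.
The ball of radius $R$ about the origin of $\R^{2n}$ is $B_R$.
Functions on phase space are real valued, $\lan u,a\ran=\int ua\,dz$, and $H^r=H^r(\R^{2n})$ is the usual Sobolev space.
The Weyl quantization $\Op_h(a)$ has kernel
\[
 K_a(x_1,x_2)=(2\pi h)^{-n}\int e^{i(x_1-x_2)\cdot p/h}\,a\Big(\frac{x_1+x_2}2,p\Big)\,dp .
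\]
A \emph{state} is a nonnegative operator $\rho$ on $L^2(\R^n)$ of trace one.
Its Wigner function $w$ is defined by $\rho=(2\pi h)^n\Op_h(w)$, so that
\begin{equation}\label{eq:wigner}
 \Tr(\rho\Op_h(a))=\lan w,a\ran,\qquad \|w\|_2^2=(2\pi h)^{-n}\Tr\rho^2\le(2\pi h)^{-n}.
\end{equation}
Throughout, $h\in(0,1]$ and $N\ge3$ is an integer.
The letter $C$ denotes exponents that depend only on $n,\nu$ and the parameters $\tau,S,\beta$ introduced below.
The letter $\kappa$ denotes constants that may depend on all the fixed data, but not on $h$, $N$, the initial value or the observable.
Both may differ between occurrences.
The threshold implicit in ``$N$ large'' has the same dependence as $\kappa$.

\section{Driven quantum and classical dynamics}\label{sec:model}

The deterministic part of the system is subject to the following assumptions.

\begin{Condition}\label{cond:system}
\begin{enumerate}[(a)]
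\item The matrix $A$ is symmetric and nonnegative.
The function $V_0\colon\T^\nu\times\R^n\to\R$ and all its derivatives in $x$ are continuous and bounded.
\item There are $c,\tau>0$ such that $|t\omega-k|\ge c(1+|t|)^{-\tau}$ for all $t\in\R$ and $k\in\Z^\nu\setminus\{0\}$.
\end{enumerate}
\end{Condition}

Part (b) holds if $\omega_2/\omega_1$ is irrational and not a Liouville number.
It therefore holds for almost every $\omega\in\R^\nu$ when $\nu\ge2$.

Let $U_1,\dots,U_m$ be the functions
\[
 \cos x_i,\quad \sin x_i,\quad \cos(x_i+x_j),\quad \sin(x_i+x_j),\qquad 1\le i\le n,\quad i<j\le n .
\]
Let $e_k(\theta)=\cos(2\pi k\cdot\theta)+\sin(2\pi k\cdot\theta)$, $k\in\Z^\nu$.
These functions form a real orthonormal basis of $L^2(\T^\nu)$.
The words ``almost every drive'' refer to the following measure.

\begin{Condition}\label{cond:drive}
For some $\varepsilon>0$, $S>\nu$ and $\beta\ge1$,
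\[
 g_l=\sum_{k\in\Z^\nu}\sigma_k X_{l,k}\,e_k,\qquad
 \sigma_k=\varepsilon\exp\big(-S(\log(2+|k|))^\beta\big),
\]
where the $X_{l,k}$ are independent standard normal variables.
\end{Condition}

If $\beta=1$, then $g\in C^k$ almost surely for every $k<S-\nu$.
If $\beta>1$, then $g\in C^\infty$ almost surely.
We put
\[
 \Lambda_N=\exp\big((\log N)^\beta\big)\ge N .
\]
In the main case $\beta=1$ we simply have $\Lambda_N=N$.

For $M>0$, let $\cV_M$ be the set of potentials
\[
 V(t,x)=V_0(\omega t,x)+\sum_{l=1}^m f_l(t)U_l(x)
\]
with $f_l$ continuous and $|f_l|\le M$.
The potential in parentheses in \eqref{eq:schr} lies in $\cV_M$ when $\|g\|_\infty\le M$.
For $V\in\cV_M$, the Wigner function of a state evolving under the Schr\"odinger equation solves (see \cite{LP})
\begin{equation}\label{eq:wigner-eq}
 \partial_tw+p\cdot\nabla_xw-Ax\cdot\nabla_pw=\Theta_h[V(t)]\,w .
\end{equation}
Here $\Theta_h[V]$ acts on $\tilde w(x,y)=\int e^{iy\cdot p}w(x,p)\,dp$ as multiplication by
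\begin{equation}\label{eq:theta}
 -\frac ih\Big(V\big(x+\tfrac h2y\big)-V\big(x-\tfrac h2y\big)\Big).
\end{equation}
This operator is bounded and skew-adjoint on $L^2(\R^{2n})$.
The Dyson series therefore gives a unitary propagator $\cQ_h(t,s)$ for \eqref{eq:wigner-eq}.

Replacing $\Theta_h[V]$ by $\Theta_0[V]=\nabla V\cdot\nabla_p$ gives the Liouville equation.
Let $\Phi_{t,s}$ be the flow, from time $s$ to time $t$, of
\[
 \dot x=p,\qquad \dot p=-Ax-\nabla V(t,x).
\]
It preserves volume, so the Liouville propagator $\cK(t,s)w=w\circ\Phi_{s,t}$ is unitary as well.
The next proposition collects standard deterministic estimates.
Their proofs are recalled in Section \ref{sec:det-pf}.

\begin{Proposition}\label{prop:det}
Assume Condition \ref{cond:system}(a) and fix $M$.
The following bounds are uniform over $V\in\cV_M$.
\begin{enumerate}[(a)]
\item (Flow) We have $|\Phi_{t,s}(z)|\le\kappa(1+|t-s|)|z|+\kappa(1+|t-s|)^2$.
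For $|t-s|\le2$, each derivative of $\Phi_{t,s}$ of order at least one is bounded.
\item (One step) Let $0\le t-s\le2$, $w\in L^2$ and $u=\cQ_h(t,s)w-\cK(t,s)w$. Then
\begin{equation}\label{eq:step-L2}
 \|u\|_{H^{-r}}\le\kappa h^{2r/3}\|w\|_2,\qquad 0\le r\le3 .
\end{equation}
There is an integer $L=L(n)$ such that, if $w$ is the Wigner function of a state and $a$ is a Schwartz function, then
\begin{equation}\label{eq:step-op}
 |\lan u,a\ran|\le\kappa h^2\sum_{i=0}^Lh^{i/2}\|a\|_{C^{3+i}} .
\end{equation}
\item (Dependence on $h$) For $t\ge0$, $h,h'\in(0,1]$ and $b\in H^1$,
\[
 \|\cQ_h(t,0)b-\cQ_{h'}(t,0)b\|_2\le\kappa(1+t)^4\Big|\frac1h-\frac1{h'}\Big|\,\|b\|_{H^1}.
\]
\end{enumerate}
\end{Proposition}

\subsection{Independent pulses inside the drive}

Fix a nonzero nonnegative function of Gevrey class $2$ with compact support in $(0,1)$.
Multiplying it by suitable quadratic polynomials, we obtain $\chi_0,\chi_1,\chi_2$ with
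\begin{equation}\label{eq:moments}
 \int_0^1\chi_q(s)\,s^{q'}\,ds=\mathbf 1_{\{q=q'\}},\qquad q,q'\in\{0,1,2\}.
\end{equation}
Over a time interval of length $N$, the drive contains independent short pulses of these shapes.
This is proved in Section \ref{sec:pulse-pf}.

\begin{Proposition}\label{prop:pulse}
Assume Conditions \ref{cond:system} and \ref{cond:drive}.
Let $N$ be large and $\ell=N^{-4}$.
On a suitable probability space one can construct $g$, continuous random functions $c_1,\dots,c_m$, and i.i.d.\ vectors $\zeta_1,\dots,\zeta_N\in\R^{3m}$ independent of $(c_l)$, with the following properties.
\begin{enumerate}[(a)]
\item With probability at least $1-e^{-N}$, for all $l$ and all $t\in[0,N]$,
\begin{equation}\label{eq:pulse}
 g_l(\omega t)=c_l(t)+\ell^{-2}\sum_{j=1}^N\sum_{q=0}^2\zeta_{j,l,q}\,\chi_q\Big(\frac{t-j}{\ell}\Big).
\end{equation}
\item Each $\zeta_j$ has a smooth density $\pi_N$ supported in $\{|\zeta|\le2\ell^2/N\}$, and
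$\|\partial^\alpha\pi_N\|_{L^1}\le\kappa(\alpha)\Lambda_N^{C|\alpha|}$ for every multi-index $\alpha$.
\end{enumerate}
\end{Proposition}

\begin{Remark}
No noise is added to the system.
The decomposition \eqref{eq:pulse} depends on $N$, but the law of $g$ does not.
\end{Remark}

\subsection{Some driven systems}

\begin{Example}
Take $n=1$, $A=0$ and $V_0=-\cos x$.
The classical Hamiltonian is
\[
 \tfrac12p^2-\big(1-g_1(\omega t)\big)\cos x+g_2(\omega t)\sin x .
\]
This is a pendulum, or an atom in an optical lattice, with modulated amplitude and phase.
No higher spatial harmonics are needed.
\end{Example}

\begin{Example}
Let $V_0$ depend only on $x$, or only on $(\theta_1,x)$.
Then \eqref{eq:schr} is an autonomous or periodically driven system with an additional weak drive of fixed size $\varepsilon$.
The unperturbed system may have any combination of invariant tori, elliptic islands and hyperbolic sets.
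\end{Example}

\section{Correspondence for individual states}\label{sec:state}

Put $K=\max(2n+1,L+3)$, and define the class of observables
\[
 \cT_R=\{a\in C_c^\infty(B_R):\|a\|_{C^K}\le1\},\qquad R\ge1 .
\]
For $w_0\in L^2(\R^{2n})$, the distance between the two evolutions up to time $N$ is measured by
\[
 D_{N,h}(w_0)=\sup_{0\le t\le N}\ \sup_{a\in\cT_N}
 \big|\lan\cQ_h(t,0)w_0-\cK(t,0)w_0,\,a\ran\big| .
\]
Both evolutions use the same drive $g$.
If $w_0$ is the Wigner function of a state that evolves into $\rho(t)$, the quantity inside the supremum is
\[
 \Big|\Tr\big(\rho(t)\Op_h(a)\big)-\int (a\circ\Phi_{t,0})\,w_0\,dz\Big| .
\]
In the following bounds the dependence on time enters only through a power of $\Lambda_N$.

\begin{Theorem}\label{thm:bound}
Assume Conditions \ref{cond:system} and \ref{cond:drive}, and fix $M>0$.
Let $w_0\in L^2(\R^{2n})$ be deterministic, and let $\lambda>0$.
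\begin{enumerate}[(a)]
\item For each $r\in[0,3]$ with $r<n$,
\[
 \Pb\big(\|g\|_\infty\le M,\ D_{N,h}(w_0)>\lambda\big)
 \le\kappa\lambda^{-2}\Lambda_N^C\,h^{4r/3}\|w_0\|_2^2+\kappa e^{-N}.
\]
\item There is $\gamma=\gamma(n)>0$ such that, if $w_0$ is the Wigner function of a state,
\[
 \Pb\big(\|g\|_\infty\le M,\ D_{N,h}(w_0)>\lambda\big)
 \le\kappa\lambda^{-2}\Lambda_N^C\,h^{2\gamma}+\kappa e^{-N}.
\]
For $n\le3$ one can take any $\gamma\in(0,n/6)$.
\end{enumerate}
\end{Theorem}

Given $\delta>0$, define the time horizon
\begin{equation}\label{eq:Nh}
 N_h=\Big\lfloor\exp\Big(\big(\delta|\log h|\big)^{1/\beta}\Big)\Big\rfloor .
\end{equation}
Then $\Lambda_{N_h}\le h^{-\delta}$, and $N_h=\lfloor h^{-\delta}\rfloor$ when $\beta=1$.

\begin{Theorem}\label{thm:state}
Assume Conditions \ref{cond:system} and \ref{cond:drive}, and let $0<\gamma'<\gamma$.
There is $\delta>0$, depending only on $n,\nu,\tau,S,\beta$ and $\gamma-\gamma'$, with the following property.
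For every deterministic family of states with Wigner functions $w_h$,
\[
 h^{-\gamma'}D_{N_h,h}(w_h)\to0\quad\text{in probability as }h\to0 .
\]
\end{Theorem}

Both theorems are proved in Section \ref{sec:state-pf}.

\begin{Remark}
\begin{enumerate}[(a)]
\item The states may be pure, and need no regularity or localization.
For a coherent state, $w_h$ is a Gaussian probability density of width $\sqrt h$, and $\cK(t,0)w_h$ is a classical ensemble.
This is the comparison proposed in \cite{BYZ}.
\item The states may depend on $V_0$, but not on $g$.
Thus Theorem \ref{thm:state} is not an estimate in operator norm.
\end{enumerate}
\end{Remark}

\section{Almost sure correspondence for ensembles}\label{sec:ensemble}

We now take initial values that do not depend on $h$.
Let $\mathsf U_h(t)$ be the propagator of \eqref{eq:schr} from time $0$ to time $t$.
For $a,b\in C_c^\infty(\R^{2n})$, the quantum correlation function is
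\[
 (2\pi h)^n\Tr\big(\mathsf U_h(t)^*\Op_h(a)\,\mathsf U_h(t)\Op_h(b)\big)=\lan\cQ_h(t,0)b,a\ran .
\]
In this setting one null set of drives serves for all values of $h$ and all observables.

\begin{Theorem}\label{thm:as}
Assume Conditions \ref{cond:system} and \ref{cond:drive}.
There is $\delta=\delta(n,\nu,\tau,S,\beta)>0$ such that the following holds, with $N_h$ given by \eqref{eq:Nh}.
For almost every $g$ there is $h_0>0$ such that
\[
 \Big|(2\pi h)^n\Tr\big(\mathsf U_h(t)^*\Op_h(a)\,\mathsf U_h(t)\Op_h(b)\big)
 -\int(a\circ\Phi_{t,0})\,b\,dz\Big|\le h^{1/10}
\]
for all $h\in(0,h_0]$, all $t\in[0,N_h]$ and all $a,b\in\cT_{N_h}$.
\end{Theorem}

\begin{Remark}
\begin{enumerate}[(a)]
\item Fix $k$, and take $\beta=1$ and $S=k+\nu+1$.
A deterministic shift of $g$ can be absorbed into $V_0$ without changing $\delta$.
Hence correspondence up to time $\lfloor h^{-\delta}\rfloor$ holds for a set of profiles that is prevalent in $C^k(\T^\nu;\R^m)$ in the sense of \cite{HSY}.
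Similarly, given $\theta\in(0,1)$, take $1<\beta<1/\theta$.
Then correspondence up to time $\exp(|\log h|^\theta)$ is prevalent in $C^\infty(\T^\nu;\R^m)$.
\item The exponents $\delta$ and $1/10$ are not optimized.
For convergence in probability, Theorem \ref{thm:bound}(a) allows any error exponent below $\min(2,2n/3)$, if $\delta$ is small enough.
\end{enumerate}
\end{Remark}

\section{Proofs for Section \ref{sec:model}}\label{sec:model-pf}

\subsection{Proof of Proposition \ref{prop:det}}\label{sec:det-pf}

(a) Let $\cA(x,p)=(p,-Ax)$.
Since $A\ge0$, we have $\|e^{t\cA}\|\le\kappa(1+|t|)$.
The force $\nabla V$ is bounded, so variation of constants gives the first claim.
The second follows from the variational equations and Gronwall's inequality, because all derivatives of the vector field are bounded.

(b) Let $a$ be a Schwartz function.
For $s'\in[s,t]$, put $w_{s'}=\cQ_h(s',s)w$ and $a_{s'}=a\circ\Phi_{t,s'}$.
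The function $a_{s'}$ is a Schwartz solution of the Liouville equation.
By (a), its $H^3$ and $C^i$ norms are at most $\kappa$ times those of $a$.
Differentiating $\lan w_{s'},a_{s'}\ran$ gives
\begin{equation}\label{eq:duhamel}
 \lan u,a\ran=\int_s^t\big\lan w_{s'},(\Theta_0-\Theta_h)a_{s'}\big\ran\,ds' .
\end{equation}
Taylor's formula at the midpoint gives
\[
 V(x_1)-V(x_2)-(x_1-x_2)\cdot\nabla V\Big(\frac{x_1+x_2}2\Big)
 =\sum_{|\alpha|=3}R_\alpha(x_1,x_2)(x_1-x_2)^\alpha ,
\]
where $R_\alpha$ and all its derivatives are bounded.
By \eqref{eq:theta} and an integration by parts in $p$, the operator $\Op_h((\Theta_0-\Theta_h)a_{s'})$ has kernel
\begin{equation}\label{eq:kernel}
 h^2\sum_{|\alpha|=3}R_\alpha(x_1,x_2)\,K_{\partial_p^\alpha a_{s'}}(x_1,x_2).
\end{equation}
Taking Hilbert--Schmidt norms shows that $\|(\Theta_0-\Theta_h)a_{s'}\|_2\le\kappa h^2\|a\|_{H^3}$.
Thus $\|u\|_{H^{-3}}\le\kappa h^2\|w\|_2$.
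Unitarity gives $\|u\|_2\le2\|w\|_2$, and interpolation yields \eqref{eq:step-L2}.

For \eqref{eq:step-op} we use the Calder\'on--Vaillancourt theorem \cite{CV}, rescaled by $\sqrt h$ in all variables.
It provides $L=L(n)$ such that the operator with kernel
$(2\pi h)^{-n}\int e^{i(x_1-x_2)\cdot p/h}f(x_1,x_2,p)\,dp$
has norm at most $\kappa\sum_{|\alpha|\le L}h^{|\alpha|/2}\|\partial^\alpha f\|_\infty$ on $L^2(\R^n)$.
So the norm of the operator with kernel \eqref{eq:kernel} is bounded by the right side of \eqref{eq:step-op}.
Each $w_{s'}$ is the Wigner function of a state, and \eqref{eq:step-op} follows from \eqref{eq:wigner} and \eqref{eq:duhamel}.

(c) We may assume $h'\le h$.
Let $w(t)=\cQ_h(t,0)b$.
It belongs to $H^1$ because $\Theta_h[V]$ is bounded on $H^1$.
For a unit vector $e\in\R^{2n}$, the derivative $(e^{t\cA}e)\cdot\nabla_z$ commutes with the left side of \eqref{eq:wigner-eq}.
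Moreover $\partial_{p_i}$ commutes with $\Theta_h[V]$, and $[\partial_{x_i},\Theta_h[V]]=\Theta_h[\partial_iV]$ has norm at most $\kappa/h$.
Duhamel's formula and the bound on $e^{\pm t\cA}$ now give
\[
 \|\nabla w(t)\|_2\le\kappa(1+t)^3h^{-1}\|b\|_{H^1}.
\]
The derivative of the multiplier \eqref{eq:theta} in $h$ is at most $\kappa h^{-2}(1+h|y|)$ in modulus. Hence
\[
 \|(\Theta_h-\Theta_{h'})w(t)\|_2
 \le\kappa\Big(\frac1{h'}-\frac1h\Big)\big(\|w(t)\|_2+h\|\nabla_pw(t)\|_2\big).
\]
Integrating in time and using the unitarity of $\cQ_{h'}$ proves (c). \qed

\subsection{Proof of Proposition \ref{prop:pulse}}\label{sec:pulse-pf}

Let $\cH$ be the Hilbert space of real functions on $\T^\nu$ with norm
\[
 \|f\|_{\cH}^2=\sum_k\sigma_k^{-2}\Big(\int_{\T^\nu} fe_k\,d\theta\Big)^2 .
\]
It is the Cameron--Martin space of each $g_l$.

We first realize the pulses by elements of $\cH$.
Write points of $\R^\nu$ as $t\omega+\theta^\perp$ with $\theta^\perp\perp\omega$.
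Let $\vartheta$ be a function of Gevrey class $2$ on $\omega^\perp$, supported in the unit ball, with $\vartheta(0)=1$.
Put $\mu=N^{-\tau-4}$ and
\[
 F_{j,q}(t\omega+\theta^\perp)=\chi_q\Big(\frac{t-j}\ell\Big)\vartheta\Big(\frac{\theta^\perp}\mu\Big),
 \qquad f_{j,q}(\theta)=\sum_{k\in\Z^\nu}F_{j,q}(\theta+k).
\]
Suppose that $t\in[0,N]$ and $F_{j,q}(t\omega+k)\ne0$.
Then $|(t'-t)\omega-k|\le\mu$ for some $t'\in[j,j+\ell]$.
For large $N$, Condition \ref{cond:system}(b) forces $k=0$. Therefore
\begin{equation}\label{eq:trace}
 f_{j,q}(\omega t)=\chi_q\Big(\frac{t-j}\ell\Big),\qquad t\in[0,N].
\end{equation}
Since $\mu\le\ell$, Gevrey regularity bounds the $k$-th Fourier coefficient of $f_{j,q}$ by $\kappa\exp(-\sqrt{\mu|k|}/\kappa)$.
The terms with $|k|\le\mu^{-2}$ contribute at most $\kappa\Lambda_N^C$ to $\|f_{j,q}\|_\cH^2$.
For the other terms $\sqrt{\mu|k|}\ge|k|^{1/4}$, so they contribute at most $\kappa$.
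We can thus choose $\varsigma=\Lambda_N^{-C}$ such that, for large $N$,
\begin{equation}\label{eq:small}
 \varsigma\le N^{-2},\qquad \varsigma^2\sum_{j=1}^N\sum_{q=0}^2\|f_{j,q}\|_\cH^2\le1 .
\end{equation}

Next we split the Gaussian field.
Let $\cH_0\subset\cH$ be the span of the $f_{j,q}$.
The field $g_l$ is the sum of a standard Gaussian vector of $\cH_0$ and an independent continuous field.
Let $\xi_{j,l,q}$ be independent standard normal variables.
By \eqref{eq:small}, the covariance operator of $\varsigma\sum_{j,q}\xi_{j,l,q}f_{j,q}$ on $\cH_0$ has trace at most one, so it is dominated by the identity.
Adding an independent Gaussian vector with the complementary covariance, we can construct $g$ in the form
\[
 g_l=g_l'+\varsigma\sum_{j,q}\xi_{j,l,q}f_{j,q},
\]
with $g'$ continuous and independent of $\xi$.
Set $c_l(t)=g_l'(\omega t)$.

Finally we truncate.
Let $\phi\colon\R^{3m}\to[0,1]$ be smooth, equal to one for $|\xi|\le1$ and to zero for $|\xi|\ge2$.
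Consider the probability density proportional to $e^{-|\xi|^2/2}\phi(\xi/N)$.
The $L^1$ norm of each of its derivatives is bounded uniformly in $N$.
Its total variation distance from the standard Gaussian law is at most $\Pb(|\xi_1|>N)\le\kappa e^{-N^2/4}$.
Couple each $\xi_j=(\xi_{j,l,q})_{l,q}$ optimally with a vector $\xi_j'$ having this density, independently over $j$ and independently of $g'$.
For large $N$, with probability at least $1-e^{-N}$ we have $\xi_j'=\xi_j$ for all $j$.
Put $\zeta_j=\ell^2\varsigma\,\xi_j'$.
Then (a) follows from \eqref{eq:trace}, and (b) follows by scaling. \qed

\section{Proofs for Section \ref{sec:state}}\label{sec:state-pf}

\subsection{Preliminary Estimates}

Fix $M$ and let $N$ be large.
In this subsection the drive on $[0,N]$ is the right side of \eqref{eq:pulse}, with \emph{deterministic} continuous $c_l$ satisfying $|c_l|\le M+1$.
Only the vectors $\zeta_j$ are random, and $\E_\zeta$ denotes expectation over them.
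All bounds are uniform in $(c_l)$.
Pulses with different $j$ have disjoint supports and size at most $\kappa/N\le1$.
The potential therefore belongs to $\cV_{M+2}$ for every realization.

We begin with the effect of a single pulse.
Fix $j\in\{1,\dots,N-1\}$ and write $\zeta=\zeta_j$.
On $[j,j+\ell]$ use the variables
\[
 s=(t-j)/\ell,\qquad v=\ell p,\qquad Z=(x,v).
\]
With $V_c(t,x)=V_0(\omega t,x)+\sum_lc_l(t)U_l(x)$, the equations of motion become
\begin{equation}\label{eq:rescaled}
 \frac{dx}{ds}=v,\qquad
 \frac{dv}{ds}=-\sum_{l,q}\zeta_{l,q}\,\chi_q(s)\nabla U_l(x)-\ell^2\big(Ax+\nabla V_c(j+\ell s,x)\big).
\end{equation}
Let $P_\zeta$ be the flow of \eqref{eq:rescaled} from $s=0$ to $s=1$.
It is the map $\Phi_{j+\ell,j}$ written in the new variables.

\begin{Lemma}\label{lem:twopoint}
There is $c_*\in(0,1)$, independent of $N$, such that the following holds for large $N$.
Let $G$ be smooth with $|G|\le1$, and put
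\[
 F(Z,Z')=\int G(P_\zeta Z)\,G(P_\zeta Z')\,\pi_N(\zeta)\,d\zeta .
\]
Let $\Omega=\{|x|\le N^3+1,\ |v|\le c_*\}$.
For $Z\in\Omega$ and $0<|Z-Z'|\le c_*$,
\begin{equation}\label{eq:F}
 |\partial^\alpha_{Z,Z'}F(Z,Z')|\le\kappa(\alpha)\Big(\frac{\Lambda_N^C}{|Z-Z'|}\Big)^{|\alpha|}.
\end{equation}
The constants do not depend on $G$.
\end{Lemma}

\begin{proof}
For $d\in[0,1]$ and $Y\in\R^{2n}$ with $\frac12\le|Y|\le2$, define
\[
 \Psi_d(Z,Y,\zeta)=\Big(P_\zeta Z,\ \int_0^1DP_\zeta(Z+s'dY)\,Y\,ds'\Big)\in\R^{4n}.
\]
For $d>0$ the second component equals $(P_\zeta(Z+dY)-P_\zeta Z)/d$.
Let $P^0_\zeta$ and $\Psi_d^0$ be the corresponding maps when the last term of \eqref{eq:rescaled} is removed.
Their derivatives are periodic in $x$ and do not depend on $N$.

We claim that $\partial_\zeta\Psi^0_d$ is onto when $v=0$, $\zeta=0$ and $d=0$.
The unperturbed trajectory then rests at $x$.
Given a variation $\dot\zeta$, put
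\[
 b_q=\sum_l\dot\zeta_{l,q}\nabla U_l(x),\qquad Q_q=\sum_l\dot\zeta_{l,q}\nabla^2U_l(x),\qquad q=0,1,2 .
\]
The vectors $b_q$ and the symmetric matrices $Q_q$ can be prescribed freely.
Indeed, the span of the $U_l$ is translation invariant, so it suffices to check this at $x=0$.
There the sines have zero Hessians, and their gradients span $\R^n$.
The cosines have zero gradients, and their Hessians span the symmetric matrices.

For free motion, a force $f(s)$ changes the final position and velocity by an invertible linear function of the moments $(\int_0^1f\,ds,\int_0^1sf\,ds)$.
Write $Y=(Y_1,Y_2)$.
The first variations of the two components of $\Psi_0^0$ are produced by the forces
\[
 -\sum_q\chi_q(s)\,b_q\qquad\text{and}\qquad-\sum_q\chi_q(s)\,Q_q(Y_1+sY_2).
\]
By \eqref{eq:moments}, their moments are, up to sign,
\[
 (b_0,\,b_1)\qquad\text{and}\qquad(Q_0Y_1+Q_1Y_2,\ Q_1Y_1+Q_2Y_2).
\]
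The first pair is arbitrary.
A symmetric matrix can send a given nonzero vector to any vector.
If $Y_1\ne0$, we obtain any second pair by taking $Q_2=0$ and choosing first $Q_1$ and then $Q_0$.
If $Y_1=0$, then $Y_2\neq0$ and we choose $Q_1$ and $Q_2$.
This proves the claim.

By periodicity and compactness, there is $c_*\in(0,1)$ such that
$\partial_\zeta\Psi^0_d(\partial_\zeta\Psi^0_d)^{\mathsf T}\ge2c_*I$ whenever $|v|,|\zeta|,d\le c_*$.
Now let $Z\in\Omega$ and $|\zeta|,d\le c_*$.
The trajectories that enter the definition of $\Psi_d$ stay in $\{|x|\le2N^3\}$.
In this region the last term of \eqref{eq:rescaled} and each of its derivatives in $x$ are $O(N^{-5})$.
Hence $\Psi_d-\Psi_d^0$ and each of its derivatives in $(Z,Y,\zeta)$ are $O(N^{-5})$.
For large $N$ it follows that
\begin{equation}\label{eq:submersion}
 \partial_\zeta\Psi_d(\partial_\zeta\Psi_d)^{\mathsf T}\ge c_*I ,
\end{equation}
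and that each derivative of $\Psi_d$ of order at least one is bounded uniformly in $N$ and $d$.
The support of $\pi_N$ is contained in $\{|\zeta|<c_*\}$.

Fix $d\in(0,c_*]$ and let $y=(Z,Y)$.
Define the vector fields
\[
 W_i=(\partial_\zeta\Psi_d)^{\mathsf T}
 \big(\partial_\zeta\Psi_d(\partial_\zeta\Psi_d)^{\mathsf T}\big)^{-1}\partial_{y_i}\Psi_d .
\]
They satisfy $\partial_{y_i}\Psi_d=(\partial_\zeta\Psi_d)W_i$.
By \eqref{eq:submersion}, they and their derivatives are bounded uniformly in $N$ and $d$.
We can write
\[
 F(Z,Z+dY)=\int\tilde G(\Psi_d)\,\pi_N\,d\zeta,\qquad \tilde G(Z_1,Z_2)=G(Z_1)G(Z_1+dZ_2),
\]
and $|\tilde G|\le1$.
For smooth $f(y,\zeta)$ supported in the support of $\pi_N$, integration by parts in $\zeta$ gives
\[
 \partial_{y_i}\int\tilde G(\Psi_d)\,f\,d\zeta
 =\int\tilde G(\Psi_d)\big(\partial_{y_i}f-\operatorname{div}_\zeta(fW_i)\big)\,d\zeta .
\]
Iterating this identity from $f=\pi_N$ and using Proposition \ref{prop:pulse}(b), we get
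\[
 \big|\partial_y^\alpha\big[F(Z,Z+dY)\big]\big|\le\kappa(\alpha)\Lambda_N^{C|\alpha|}.
\]
Passing from $(Z,Y)$ to $(Z,Z')=(Z,Z+dY)$ costs a factor $\kappa/d$ for each derivative.
At a given pair $(Z,Z')$ we take $d=|Z-Z'|$, and obtain \eqref{eq:F}.
\end{proof}

The next lemma is the main estimate.
Its constants involve no derivative of $G$.

\begin{Lemma}\label{lem:sobolev}
Let $0\le r<n$.
Let $G$ be a deterministic smooth function with $|G|\le1$, such that $G\circ\Phi_{j+\ell,j}$ is supported in $B_{N^3}$ for every value of $\zeta_j$.
Then, for every deterministic $u\in L^2(\R^{2n})$,
\[
 \E_\zeta\big|\lan u,G\circ\Phi_{j+\ell,j}\ran\big|^2\le\kappa\Lambda_N^C\|u\|_{H^{-r}}^2 .
\]
\end{Lemma}

\begin{proof}
The substitution $v=\ell p$ replaces $u$ by $\ell^{-n}u(x,v/\ell)$.
This increases the $H^{-r}$ norm by a factor of at most $\ell^{-n/2}$.
So it suffices to prove the bound for $G\circ P_\zeta$, assuming that this function is supported in $\{|x|\le N^3,\ |v|\le1/N\}$.

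Take a partition of unity on this set with at most $\kappa N^{3n}$ members.
We choose them with uniformly bounded derivatives, and with supports contained in $\Omega$ and of diameter at most $c_*$.
By Minkowski's inequality it suffices to treat one member $\phi$.
We have
\[
 \E_\zeta\big|\lan u,\phi\,(G\circ P_\zeta)\ran\big|^2
 =\iint u(Z)\,\phi(Z)F(Z,Z')\phi(Z')\,u(Z')\,dZ\,dZ' .
\]
Choose a smooth $\vartheta$ supported in $\{\frac12\le|Y|\le2\}$ with $\sum_{i\ge0}\vartheta(2^iY)=1$ for $0<|Y|\le1$.
Let $T_i$ be the integral operator with kernel
\[
 F_i(Z,Z')=\vartheta\big(2^i(Z-Z')\big)\,\phi(Z)F(Z,Z')\phi(Z').
\]
The double integral equals $\sum_{i\ge0}\lan u,T_iu\ran$.
When one variable is fixed, $F_i$ is supported in a set of volume at most $\kappa2^{-2ni}$ in the other.
By \eqref{eq:F} and Schur's test, the operator with kernel $\partial_Z^\alpha\partial_{Z'}^{\alpha'}F_i$ has norm at most
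\[
 \kappa\,2^{-2ni}\big(2^i\Lambda_N^C\big)^{|\alpha|+|\alpha'|}
\]
on $L^2$.
Applying this for $|\alpha|,|\alpha'|\le n$ gives
\[
 \|T_i\|_{L^2\to L^2}\le\kappa2^{-2ni},\qquad \|T_i\|_{H^{-n}\to H^n}\le\kappa\Lambda_N^C .
\]
By interpolation, $\|T_i\|_{H^{-r}\to H^r}\le\kappa\Lambda_N^C2^{-2(n-r)i}$.
This is summable in $i$ because $r<n$.
\end{proof}

To make the estimates uniform in the test function we use a Fourier expansion.

\begin{Lemma}\label{lem:sup}
Let $\Gamma$ be a random continuous seminorm on $L^2(\R^{2n})$ and let $R\ge1$.
Suppose that $\E_\zeta\Gamma(a)^2\le\epsilon^2\|a\|_\infty^2$ for all $a\in C_c^\infty(B_{2R})$. Then
\[
 \E_\zeta\sup_{a\in\cT_R}\Gamma(a)^2\le\kappa R^{4n+2}\epsilon^2 .
\]
\end{Lemma}

\begin{proof}
Take $\phi\in C_c^\infty(B_{2R})$ with $0\le\phi\le1$ and $\phi=1$ on $B_R$.
For $k\in\Z^{2n}$ put $\phi_k(z)=\phi(z)e_k(z/4R)$, where $e_k$ is defined by the same formula as on $\T^\nu$.
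Expanding $a\in\cT_R$ on the cube $[-2R,2R]^{2n}$ gives $a=\sum_k\hat a_k\phi_k$, with
$|\hat a_k|\le\kappa R^{2n+1}(1+|k|)^{-2n-1}$. Hence
\[
 \sup_{a\in\cT_R}\Gamma(a)\le\kappa R^{2n+1}\sum_k(1+|k|)^{-2n-1}\Gamma(\phi_k).
\]
Since $\|\phi_k\|_\infty\le2$, Minkowski's inequality gives the claim.
\end{proof}

\begin{Lemma}\label{lem:moment}
\begin{enumerate}[(a)]
\item If $r\in[0,3]$, $r<n$ and $w_0\in L^2$, then $\E_\zeta D_{N,h}(w_0)^2\le\kappa\Lambda_N^Ch^{4r/3}\|w_0\|_2^2$.
\item There is $\gamma=\gamma(n)>0$ such that $\E_\zeta D_{N,h}(w_0)^2\le\kappa\Lambda_N^Ch^{2\gamma}$ whenever $w_0$ is the Wigner function of a state.
\end{enumerate}
\end{Lemma}

\begin{proof}
Set
\[
 \iota=\frac1{4(L+3)},\qquad\gamma=\min\Big(\frac14,\frac{n\iota}2\Big).
\]
Let $\epsilon=h^{2r/3}\|w_0\|_2$ in case (a), and $\epsilon=h^\gamma$ in case (b).
Write $w(t)=\cQ_h(t,0)w_0$, and for $j,J\in\{1,\dots,N\}$ define
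\[
 u_j=\big(\cQ_h(j,j-1)-\cK(j,j-1)\big)w(j-1),\qquad E_J=\sum_{j=1}^{J-1}\cK(J,j)u_j .
\]
For $t\in[0,N]$ and $J=\max(1,\lfloor t\rfloor)$, telescoping gives
\begin{equation}\label{eq:telescope}
 w(t)-\cK(t,0)w_0=\cK(t,J)E_J+\big(\cQ_h(t,J-1)-\cK(t,J-1)\big)w(J-1).
\end{equation}
We test this identity against $a\in\cT_N$.
By Proposition \ref{prop:det}(b), the last term contributes at most $\kappa N^n\epsilon$ in both cases.
The first term contributes $\lan E_J,a\circ\Phi_{t,J}\ran$.
Since $|t-J|\le1$, Proposition \ref{prop:det}(a) shows that $a\circ\Phi_{t,J}\in\kappa\cT_R$ for some $R\le\kappa N$. Thus
\[
 D_{N,h}(w_0)\le\kappa N^n\epsilon+\kappa\sum_{J=1}^N\sup_{a\in\cT_R}|\lan E_J,a\ran| .
\]
Now $\lan E_J,a\ran=\sum_{j<J}\lan u_j,a\circ\Phi_{J,j}\ran$.
By Lemma \ref{lem:sup} and Minkowski's inequality, it remains to prove that
\begin{equation}\label{eq:goal}
 \E_\zeta\big|\lan u_j,a\circ\Phi_{J,j}\ran\big|^2\le\kappa\Lambda_N^C\epsilon^2
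\end{equation}
for $1\le j<J\le N$ and $a\in C_c^\infty(B_{2R})$ with $|a|\le1$.

Write $a\circ\Phi_{J,j}=G\circ\Phi_{j+\ell,j}$, where $G=a\circ\Phi_{J,j+\ell}$.
By Proposition \ref{prop:det}(a), the function $a\circ\Phi_{J,j}$ is supported in $B_{\kappa N^2}\subset B_{N^3}$ for every realization.
The function $u_j$ depends only on the drive before time $j$, and $G$ depends only on the drive after time $j+\ell$.
Neither depends on $\zeta_j$.
We may therefore condition on $(\zeta_i)_{i\ne j}$ and apply Lemma \ref{lem:sobolev}.

In case (a), the bound \eqref{eq:step-L2} and unitarity give $\|u_j\|_{H^{-r}}\le\kappa\epsilon$.
This proves \eqref{eq:goal}.

In case (b) we separate high and low frequencies.
Let $\eta=h^{1/2+\iota}$.
Let $\Pi$ be the Fourier multiplier on $\R^{2n}$ with symbol $\phi(\eta\,\cdot)$, where $\phi$ is smooth, even, compactly supported and equal to one on the unit ball. Then
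\[
 \lan u_j,a\circ\Phi_{J,j}\ran
 =\lan(1-\Pi)u_j,a\circ\Phi_{J,j}\ran+\lan u_j,\Pi(a\circ\Phi_{J,j})\ran .
\]
For the first term take $r=n(1+\iota)/(1+2\iota)<n$.
By unitarity and \eqref{eq:wigner},
\[
 \|(1-\Pi)u_j\|_{H^{-r}}\le\kappa\eta^r\|u_j\|_2\le\kappa\eta^rh^{-n/2}=\kappa h^{n\iota/2}.
\]
So Lemma \ref{lem:sobolev} bounds the second moment of this term by $\kappa\Lambda_N^Ch^{n\iota}$.
For the second term, $|a|\le1$ implies $\|\Pi(a\circ\Phi_{J,j})\|_{C^i}\le\kappa(i)\eta^{-i}$.
Since $w(j-1)$ is the Wigner function of a state, \eqref{eq:step-op} gives
\[
 |\lan u_j,\Pi(a\circ\Phi_{J,j})\ran|\le\kappa\sum_{i=0}^Lh^{2+i/2}\eta^{-3-i}
 \le\kappa h^{1/2-(L+3)\iota}=\kappa h^{1/4}.
\]
This proves \eqref{eq:goal} in case (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:bound}}

We may assume that $N$ is large, since for bounded $N$ the term $\kappa e^{-N}$ can be made larger than one.
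Use the probability space of Proposition \ref{prop:pulse}.
If $\|g\|_\infty\le M$ and \eqref{eq:pulse} holds, then $|c_l|\le M+1$ on $[0,N]$.
Let $X$ be a nonnegative measurable function of the drive on $[0,N]$.
Conditioning on $(c_l)$ and applying Chebyshev's inequality gives
\begin{equation}\label{eq:transfer}
 \Pb\big(\|g\|_\infty\le M,\ X>\lambda\big)\le\lambda^{-2}\sup_{|c_l|\le M+1}\E_\zeta X^2+e^{-N}.
\end{equation}
Taking $X=D_{N,h}(w_0)$ and using Lemma \ref{lem:moment} proves (a) and (b).
If $n\le3$, part (a) and \eqref{eq:wigner} give (b) with $\gamma=2r/3-n/2$.
This number tends to $n/6$ as $r\uparrow n$. \qed

\subsection{Proof of Theorem \ref{thm:state}}

Let $C$ be the exponent in Theorem \ref{thm:bound}(b), and choose $\delta$ with $C\delta<2(\gamma-\gamma')$.
For all $M,\lambda>0$ and small $h$,
\[
 \Pb\big(D_{N_h,h}(w_h)>\lambda h^{\gamma'}\big)
 \le\Pb(\|g\|_\infty>M)+\kappa\lambda^{-2}h^{2(\gamma-\gamma')-C\delta}+\kappa e^{-N_h}.
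\]
Let $h\to0$ and then $M\to\infty$. \qed

\section{Proofs for Section \ref{sec:ensemble}}\label{sec:ensemble-pf}

\subsection{Preliminary Estimates}

The quantity to be bounded is
\[
 D_N^*(h)=\sup_{b\in\cT_N}D_{N,h}(b).
\]
It is nondecreasing in $N$.

\begin{Lemma}\label{lem:star}
Fix $M>0$. For every $\lambda>0$,
\begin{equation}\label{eq:star-prob}
 \Pb\big(\|g\|_\infty\le M,\ D_N^*(h)>\lambda\big)\le\kappa\lambda^{-2}\Lambda_N^Ch^{33/25}+\kappa e^{-N}.
\end{equation}
On the event $\{\|g\|_\infty\le M\}$, for all $h,h'\in(0,1]$,
\begin{equation}\label{eq:star-lip}
 |D_N^*(h)-D_N^*(h')|\le\kappa N^{2n+4}\Big|\frac1h-\frac1{h'}\Big| .
\end{equation}
\end{Lemma}

\begin{proof}
For \eqref{eq:star-prob} we may again take $N$ large.
The map $b\mapsto D_{N,h}(b)$ is a continuous seminorm on $L^2$.
If $b$ is supported in $B_{2N}$, then $\|b\|_2\le\kappa N^n\|b\|_\infty$.
Lemma \ref{lem:moment}(a) with $r=99/100$, followed by Lemma \ref{lem:sup}, gives
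$\E_\zeta D_N^*(h)^2\le\kappa\Lambda_N^Ch^{33/25}$.
Now \eqref{eq:star-prob} follows from \eqref{eq:transfer}.

Functions in $\cT_N$ have $H^1$ norm at most $\kappa N^n$, and the classical evolution does not depend on $h$.
So \eqref{eq:star-lip} follows from Proposition \ref{prop:det}(c).
\end{proof}

\subsection{Proof of Theorem \ref{thm:as}}

Fix $M$.
For a large integer $i$, consider the values of $h$ with $1/h\in[2^i,2^{i+1}]$, and put
\[
 N=N_{2^{-i-1}},\qquad\lambda=\tfrac14\,2^{-i/10}.
\]
For these $h$ we have $N_h\le N\le\Lambda_N\le2^{(i+1)\delta}$ and $2\lambda\le h^{1/10}$.

Choose a grid for $1/h$ in $[2^i,2^{i+1}]$ with mesh $\lambda/(\kappa N^{2n+4})$, where $\kappa$ is the constant in \eqref{eq:star-lip}.
It has at most $\kappa N^{2n+4}2^{11i/10}$ points.
Suppose that $\|g\|_\infty\le M$ and that $D_N^*\le\lambda$ at every grid point.
Then \eqref{eq:star-lip} gives $D^*_{N_h}(h)\le D_N^*(h)\le h^{1/10}$ throughout the interval.
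By \eqref{eq:star-prob} and a union bound,
\begin{align*}
 &\Pb\Big(\|g\|_\infty\le M,\ D^*_{N_h}(h)>h^{1/10}\text{ for some $h$ with }1/h\in[2^i,2^{i+1}]\Big)\\
 &\qquad\le\kappa\Lambda_N^C\,2^{11i/10}\big(2^{i/5}\,2^{-33i/25}+e^{-N}\big)
 \le\kappa\,2^{(C\delta-1/50)i}+\kappa\,2^{(C\delta+11/10)i}e^{-N}.
\end{align*}
The exponent $C$ does not depend on $M$ or $V_0$.
Take $\delta=1/(100C)$.
By \eqref{eq:Nh}, $N$ grows faster than any power of $i$, so the right side is summable in $i$.
The Borel--Cantelli lemma shows that, almost surely on $\{\|g\|_\infty\le M\}$, we have $D^*_{N_h}(h)\le h^{1/10}$ for all sufficiently small $h$.
Since $\|g\|_\infty<\infty$ almost surely, the theorem follows by letting $M$ run through the integers. \qed

\begin{thebibliography}{99}

\bibitem{BYZ} L. E. Ballentine, Y. Yang and J. P. Zibin, \emph{Inadequacy of Ehrenfest's theorem to characterize the classical regime}, Phys. Rev. A 50 (1994).

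\bibitem{BGP} D. Bambusi, S. Graffi and T. Paul, \emph{Long time semiclassical approximation of quantum flows: a proof of the Ehrenfest time}, Asymptot. Anal. 21 (1999).

\bibitem{BZ} G. P. Berman and G. M. Zaslavsky, \emph{Condition of stochasticity in quantum nonlinear systems}, Physica A 91 (1978).

\bibitem{Bismut} J.-M. Bismut, \emph{Martingales, the Malliavin calculus and hypoellipticity under general H\"ormander's conditions}, Z. Wahrsch. Verw. Gebiete 56 (1981).

\bibitem{BR} A. Bouzouina and D. Robert, \emph{Uniform semiclassical estimates for the propagation of quantum observables}, Duke Math. J. 111 (2002).

\bibitem{CV} A. P. Calder\'on and R. Vaillancourt, \emph{A class of bounded pseudo-differential operators}, Proc. Nat. Acad. Sci. U.S.A. 69 (1972).

\bibitem{CGS} G. Casati, I. Guarneri and D. L. Shepelyansky, \emph{Anderson transition in a one-dimensional system with three incommensurate frequencies}, Phys. Rev. Lett. 62 (1989).

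\bibitem{Chan} J. Chan, \emph{Method of variations of potential of quasi-periodic Schr\"odinger equations}, Geom. Funct. Anal. 17 (2008).

\bibitem{Chulaevsky} V. Chulaevsky, \emph{Anderson localization for generic deterministic operators}, J. Funct. Anal. 262 (2012).

\bibitem{DKK} D. Dolgopyat, V. Kaloshin and L. Koralov, \emph{Sample path properties of the stochastic flows}, Ann. Probab. 32 (2004).

\bibitem{GZ} J. Galkowski and M. Zworski, \emph{Classical--quantum correspondence in Lindblad evolution}, arXiv:2403.09345.

\bibitem{HRR1} F. Hern\'andez, D. Ranard and C. J. Riedel, \emph{Ehrenfest's theorem beyond the Ehrenfest time}, arXiv:2306.13717.

\bibitem{HRR2} F. Hern\'andez, D. Ranard and C. J. Riedel, \emph{Classical correspondence beyond the Ehrenfest time for open quantum systems with general Lindbladians}, arXiv:2307.05326.

\bibitem{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

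\bibitem{IV} M. Ingremeau and M. Vogel, \emph{Emergence of Gaussian fields in noisy quantum chaotic dynamics}, arXiv:2306.11617.

\bibitem{LP} P.-L. Lions and T. Paul, \emph{Sur les mesures de Wigner}, Rev. Mat. Iberoamericana 9 (1993).

\bibitem{Moy} J. Moy, \emph{A long time Gutzwiller trace formula for perturbations of Schr\"odinger operators near Anosov energy levels}, arXiv:2610.09046.

\bibitem{OAH} E. Ott, T. M. Antonsen and J. D. Hanson, \emph{Effect of noise on time-dependent quantum chaos}, Phys. Rev. Lett. 53 (1984).

\bibitem{Schubert} R. Schubert, \emph{Semiclassical behaviour of expectation values in time evolved Lagrangian states for large times}, Comm. Math. Phys. 256 (2005).

\bibitem{TH} S. Tomsovic and E. J. Heller, \emph{Semiclassical dynamics of chaotic motion: unexpected long-time accuracy}, Phys. Rev. Lett. 67 (1991).

\bibitem{WB} N. Wiebe and L. E. Ballentine, \emph{Quantum mechanics of Hyperion}, Phys. Rev. A 72 (2005).

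\bibitem{Zurek} W. H. Zurek, \emph{Decoherence, chaos, quantum-classical correspondence, and the algorithmic arrow of time}, Physica Scripta T76 (1998).

\end{thebibliography}

\end{document}
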